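\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\di}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\T}{\mathcal{T}}

\begin{document}
\title[Supersonic Flow past a Yawed Cone]{Supersonic Flow past a Yawed Cone and Ferri's Vortical Singularity for the Three-Dimensional Full Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the steady full Euler equations have a conical solution with an attached shock-front for a uniform supersonic stream past a circular cone at a small nonzero angle of attack. The result holds for every adiabatic exponent and upstream Mach number, along the weak branch up to its first turning point, and also for nearly circular elliptic cones. The solution has the structure predicted by Ferri: the first-order expansion of the pressure is uniformly valid, while the entropy has an exponentially thin layer on the cone and is discontinuous at the leeward generator. The proof combines an elliptic--hyperbolic decomposition of the Euler system on the sphere, a comparison argument for all Fourier modes of a nonlocal linear problem, and estimates for porous cones that are uniform as the suction vanishes.
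\end{abstract}
\maketitle

\section{Introduction}

Supersonic flow past a cone is one of the basic problems of gas dynamics. For a circular cone aligned with the stream, it reduces to the ordinary differential equation of Taylor--Maccoll \cite{TM,CF}. For a slightly inclined cone, Stone \cite{St} computed the correction of first order in the angle of attack. Ferri \cite{Fe} noticed that this correction cannot be right on the cone, where it gives a nonconstant entropy. He predicted a thin vortical layer, and a generator at which all stream surfaces meet and the entropy is multivalued. This picture was later refined by formal asymptotic methods (cf. \cite{Cg,Mu,Mel}).

In this paper, we show that such a flow exists. We consider the steady full Euler equations
\begin{equation}\label{euler}
\di(\rho u\otimes u)+\nabla p=0,\qquad \di(\rho u)=0,\qquad \di(\rho Eu)=0
\end{equation}
in $\mathbb R^3$ for a polytropic gas with exponent $\gamma>1$. Here $E=\frac12|u|^2+h$, the enthalpy is $h=\frac{\gamma p}{(\gamma-1)\rho}$, and the sonic speed $c$ is given by $c^2=(\gamma-1)h$. We normalize the entropy by $p=(\rho e^S)^\gamma$, so that $dh=h\,dS+dp/\rho$. The incoming flow is uniform, with speed $u_\infty>c_\infty$, and $E$ takes its upstream value everywhere.

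A flow is \emph{conical} if it is constant on rays from the origin. Its velocity is then $u=we_r+V$, where $w$ is a function on $\mathbf S^2$ and the \emph{cross-flow} $V$ is a vector field on $\mathbf S^2$. We call the integral curves of $V$ streamlines. System \eqref{euler} becomes
\begin{equation}\label{con}
\di(\rho V)+2\rho w=0,\quad D_VV+wV+\frac{\nabla p}{\rho}=0,\quad D_Vw=|V|^2,\quad D_VS=0,
\end{equation}
where $D_V$ is the covariant derivative along $V$ and all operators now act on $\mathbf S^2$.

Let $(\theta,\vp)$ be spherical coordinates about the upstream direction, and let $\theta_M=\arcsin(c_\infty/u_\infty)$. Each shock angle $\theta_s\in(\theta_M,\pi/2)$ determines a Taylor--Maccoll flow past a cone of half-angle $\theta_c=\Theta(\theta_s)$; see \S2.4. We call it a \emph{background solution} and mark it by the subscript $b$. The subscripts $c$ and $s$ denote its values on the cone and just behind the shock. A background solution is \emph{weak} if $\theta_s$ lies in an interval on which $\Theta'>0$ and which contains a shock angle whose flow is supersonic up to the cone. By Lemmas \ref{Lbg} and \ref{LS}, this includes all the supersonic background solutions, and the whole branch from $\theta_M$ to the first zero of $\Theta'$.

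We perturb the cone to $\mathcal C_\e=\{\theta<\beta(\vp,\e)\}$. We assume that $\beta$ is smooth, that it is even and $2\pi/n$-periodic in $\vp$ for some $n\ge1$, and that
\[
\beta(\vp,0)=\theta_c,\qquad \dot\beta(\vp):=\p_\e\beta(\vp,0)=\sum_m\beta_m\cos m\vp\quad\text{(a finite sum)}.
\]
The linear theory gives the first-order surface pressure $P_1(\vp)=\sum_m\pi_m\beta_m\cos m\vp$, with the positive constants $\pi_m$ in \eqref{pim}. We require it to decrease strictly between consecutive planes of symmetry:
\begin{equation}\tag{M}
P_1'(\vp)/\sin n\vp<0\qquad\text{on }[0,\pi/n],
\end{equation}
the quotient being extended by continuity. This always holds when $\dot\beta=\cos n\vp$. The circular cone at angle of attack $\e$ is the case $n=1$, and elliptic cones at zero incidence are the case $n=2$.

Let $x$ be the distance to $\mathcal C_\e$ on $\mathbf S^2$. When used together with $x$, the letter $\vp$ denotes the arc length of the nearest point of $\p\mathcal C_\e$, measured from the meridian $\vp=0$ and rescaled to period $2\pi$. The metric is then $dx^2+G^2d\vp^2$. We write $V=v\,\p_x+z\,G^{-1}\p_\vp$, regard the background solution as a function of $x=\theta-\theta_c$, and set $\ell=\theta_s-\theta_c$.

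\begin{theorem}[Main Theorem]\label{T1}
Let the background solution be weak, and let {\rm(M)} hold. There is $\e_0>0$ such that, for $0<\e\le\e_0$, system \eqref{euler} has a conical shock solution past $\mathcal C_\e$, with the symmetries of $\mathcal C_\e$ and the following properties.
\begin{itemize}
\item[(i)] The shock-front is $x=\psi(\vp)$ with $\psi\in C^{2,3/4}$. The functions $p,\rho,w,V$ are bounded and $C^1$ in $\{0<x\le\psi(\vp)\}$ and solve \eqref{con}. The Rankine--Hugoniot conditions and the entropy condition hold on the shock-front. The functions $p$ and $v$ extend continuously to $x=0$, where $v=0$.
\item[(ii)] With the first-order flow $(\psi_1,V_1,p_1)$ of {\rm\S2.6}, as $\e\to0$,
\[
\|\psi-\ell-\e\psi_1\|_{C^2}+\sup|V-V_b-\e V_1|+\sup|p-p_b-\e p_1|=o(\e).
\]
\item[(iii)] Every streamline in $0<\vp\le\pi/n$ converges to the leeward point $(0,\pi/n)$. At each point $(0,\vp)$ with $0\le\vp<\pi/n$, the entropy has a limit, equal to its value on the windward streamline $\vp=0$. At the leeward point, its limit values fill the whole range of $S$ on the shock-front, an interval of length comparable to $\e$. In particular, $S$ and $\rho$ are discontinuous there.
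\end{itemize}
\end{theorem}

For the yawed circular cone we also obtain the profile of the vortical layer.

\begin{theorem}\label{T2}
For every weak background solution, Theorem {\rm\ref{T1}} applies to the circular cone of half-angle $\theta_c$ at angle of attack $\e$. Uniformly in the flow region with $0<\vp<\pi$,
\[
S=S_b+\e\,\mathsf s\cos a+o(\e),\qquad
\tan\frac a2=(1+o(1))\,x^{(\nu+o(1))\e}\tan\frac\vp2 .
\]
Here $a$ is the value of $\vp$ at which the streamline through $(x,\vp)$ leaves the shock-front, $\mathsf s>0$ is a constant, and $\nu=\pi_1/(2\rho_cw_c^2\sin^2\theta_c)$.
\end{theorem}

Conical flows without axial symmetry were constructed for the potential equation by S.~Chen \cite{Ch1}. See \cite{ChF,LWY} for the stability of conical shocks in that model and \cite{Lo} for the Chaplygin gas. These flows carry no vorticity. For the Euler system, axisymmetric flows past straight and curved cones were treated in \cite{LL,Ch2,LQSY}. Chen--Li \cite{CL1,CL2} studied the stability of the axisymmetric conical shock and the flow past pointed bodies close to a circular cone. The type of \eqref{con} was analyzed in \cite{HS}. As far as we know, no earlier work constructs the conical Euler flow of a polytropic gas past a yawed cone or establishes its singularity.

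Our starting point is the approach of G.-Q.~Chen and Yuan \cite{CY} to spherical transonic shocks. They split the Euler system on a Riemannian manifold into an elliptic equation for the pressure, transport equations for the entropy and vorticity, and a Hodge system for the velocity. They reduce linear uniqueness to one overdetermined ordinary differential problem for each harmonic, and call its insolvability the S-Condition. We carry out this program for \eqref{con} on $\mathbf S^2$ and prove the corresponding S-Condition. Our velocity system has the deformation--curl form of Weng--Xin \cite{WX}, and we use the classical Clebsch representation (cf. \cite{SW}).

The new difficulty is that $V_b$ vanishes on the whole cone. Streamlines spend an infinite time near it, and the perturbed vorticity is unbounded. We deal with this in three ways. The distance of a streamline from the cone is controlled by the mass flux beneath it, which requires no bound on $\nabla V$. The most singular part of the vorticity is a derivative of a small function, so the velocity system controls $V$ in the mean on discs of radius comparable to $|V|$. On such discs the pressure system, in which the entropy is not differentiated, turns the mean bounds into pointwise ones.

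We do not prove uniqueness. We also do not treat cones without a plane of symmetry, since we use the vanishing of the vorticity on the meridians through the stagnation points of $V$.

The paper is arranged as follows. In \S2, we reduce the equations and solve the linearized problem. In \S3, we set up an iteration mapping for a porous cone. Its fixed points are estimated in \S4, and the theorems are proved in \S5. Appendix A collects the elliptic estimates that we use.

\section{Reduction of the Conical Euler System and the Linearized Problem}

\subsection{The Euler Equations on $\mathbf S^2$}

Set $h=E-\frac12(w^2+|V|^2)$ and $\varrho=h^{1/(\gamma-1)}$. Then $\rho$ is a constant multiple of $\varrho e^{-\gamma S/(\gamma-1)}$. Let $\bar V$ be the $1$-form corresponding to $V$, and define $\omega=\curl V$ by $d\bar V=\omega\,\vol$.

\begin{lemma}\label{Lcl}
If $C^1$ functions $w,V,S,\zeta$ satisfy $h>0$ and
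\begin{equation}\label{cl}
V=\nabla w+\zeta\nabla S,\quad D_VS=0,\quad D_V\zeta+w\zeta=h,\quad \di(\varrho V)+2\varrho w=0,
\end{equation}
then \eqref{con} holds.
\end{lemma}

\begin{proof}
The first two equations give $D_Vw=|V|^2$. The second and fourth give the conservation of mass. Since $d\bar V=d\zeta\wedge dS$, we have $D_VV=\frac12\nabla|V|^2+(h-w\zeta)\nabla S$. Adding $wV=w\nabla w+w\zeta\nabla S$ yields $-\nabla h+h\nabla S=-\nabla p/\rho$.
\end{proof}

When $D_Vw=|V|^2$, the last equation of \eqref{cl} is equivalent to
\begin{equation}\label{def}
\di V-c^{-2}\langle D_VV,V\rangle=-w\,(2-c^{-2}|V|^2).
\end{equation}
Together with an equation for $\curl V$, this is an elliptic system if $|V|<c$. For $H=E-\frac12w^2-w\zeta$, we also find
\begin{equation}\label{H}
h-w\zeta=H-\tfrac12|V|^2,\qquad D_VH+wH=-(\tfrac12w+\zeta)|V|^2 .
\end{equation}

\subsection{The Jump Conditions on a Conical Shock-Front}

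Ahead of the shock-front, $w_\infty=u_\infty\cos\theta$ and $V_\infty=\nabla w_\infty$. Let $u_-$ and $u_+$ be the normal speeds ahead of and behind it, and $[u]=u_--u_+$. The Rankine--Hugoniot conditions state that $E$, $w$, and the tangential part of $V$ are continuous, and that $\rho u_+=\rho_\infty u_-$ and $p-p_\infty=\rho u_+[u]$. They determine $u_+$ and $S$ as functions of $u_->c_\infty$, with the classical relations
\begin{equation}\label{pr}
u_-u_+=\frac{2(\gamma-1)}{\gamma+1}\Big(h+\frac{u_+^2}2\Big),\qquad h\frac{dS}{du_-}=\frac{[u]^2}{u_-}.
\end{equation}
The first is Prandtl's relation, which also reads $\frac{\gamma+1}2u_+[u]=c^2-u_+^2$. The second follows by differentiating the jump conditions and using $h\,dS=dh-dp/\rho$.

On $x=\psi(\vp)$, the jump conditions therefore take the form
\begin{equation}\label{RH}
w=w_\infty,\quad \psi'=-G\,\frac{z-z_\infty}{v-v_\infty},\quad
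v=\mathcal V(\e,\vp,\psi,\psi'),\quad S=\mathcal S(\e,\vp,\psi,\psi').
\end{equation}
The functions $\mathcal V,\mathcal S$ are smooth, $2\pi/n$-periodic in $\vp$, and invariant under $(\vp,\psi')\mapsto(-\vp,-\psi')$. At $\e=0$ they do not depend on $\vp$. With $s=|\sin n\vp|$, it follows that
\begin{equation}\label{RHs}
|\p_\vp(\mathcal V,\mathcal S)|\le C\e(s+|\psi'|),\qquad |\p_{\psi'}(\mathcal V,\mathcal S)|\le C(\e s+|\psi'|).
\end{equation}

\subsection{An Elliptic System for the Pressure}

Let $\p_2=G^{-1}\p_\vp$ and $\Gamma=\p_xG/G$. In components, \eqref{con} gives
\begin{gather*}
D_Vv-\Gamma z^2+wv+\p_xp/\rho=0,\qquad D_Vz+\Gamma vz+wz+\p_2p/\rho=0,\\
\p_xv+\p_2z+\Gamma v+2w+D_Vp/(\rho c^2)=0 .
\end{gather*}
Where $z\ne0$, put $k=v/z$. Then $z^2\p_2k=D_Vv-v(\p_xv+\p_2z)$ and $z^2\p_xk=z(\p_xv+\p_2z)-D_Vz$. Hence
\begin{equation}\label{pk}
\begin{aligned}
\rho z^2\p_2k+\p_xp-c^{-2}vD_Vp&=\rho(wv+\Gamma|V|^2),\\
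\rho z^2\p_xk-\p_2p+c^{-2}zD_Vp&=-\rho wz .
\end{aligned}
\end{equation}
This is the pressure equation in first-order form, as is customary for plane flows. It contains no derivatives of $\rho$, $w$, or $z$. The gradient of $z$ is recovered from
\begin{equation}\label{gz}
k\p_xz+\p_2z=-\frac{\p_2p}{\rho z}-w-\Gamma v,\qquad \p_xz-k\p_2z=\omega+z\p_2k-\Gamma z .
\end{equation}

\subsection{The Background Solutions}

In \S2.4 and \S2.5 we omit the subscript $b$, and a prime on a function of $\theta$ denotes $d/d\theta$. Put $M=|v|/c$, $A=1-M^2$, $Q^2=w^2+v^2$, and $u_\perp=w\sin\theta+v\cos\theta$. The Taylor--Maccoll problem is
\[
w'=v,\qquad v'+w=-K,\qquad K:=\frac{u_\perp}{A\sin\theta},
\]
with $w=u_\infty\cos\theta_s$ and $v=-u_+$ at $\theta_s$, where $u_-=u_\infty\sin\theta_s$. The first part of the next lemma is classical \cite{CF}.

\begin{lemma}\label{Lbg}
The solution extends to an angle $\theta_c=\Theta(\theta_s)>0$ at which $v=0$ and $v'=-2w$. On $(\theta_c,\theta_s]$ we have $v<0$, $w\ge w_s$, $K>0$, and $A\ge A_s>0$. The function $\Theta$ is smooth. If $\theta_s$ is close to $\theta_M$, the flow is supersonic up to the cone.
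\end{lemma}

\begin{proof}
We have $u_\perp(\theta_s)=[u]\cos\theta_s>0$ and $u_\perp'=-u_\perp\cot\theta/A$. Thus, while $v<0$ and $A>0$, we have $K>0$, $w>|v|\cot\theta$, and
\[
(M^2)'=c^{-2}|v|\big(2(K+w)+(\gamma-1)M^2K\big)\ge2M^2\cot\theta .
\]
As $\theta$ decreases, $A$, $w$, $c$, and $u_\perp\sin\theta$ increase. Since $u_\perp\le\sqrt{2E}$, the function $v$ must vanish at a positive angle. There $v'=-2w\ne0$, so $\Theta$ is smooth.

The inequality $M'\ge M\cot\theta$ shows that $u_\perp M/\sqrt A$ is nondecreasing in $\theta$. Its value $d$ at $\theta_s$ is $O([u]^{1/2})$ by Prandtl's relation, so $d\to0$ as $\theta_s\to\theta_M$. Now
\[
\tfrac12(Q^2)'=|v|K\le\frac{cd}{\sqrt A\sin\theta}\le\frac{cd}{\cos\theta_s}\,\frac{M'}{M\sqrt{1-M^2}} .
\]
So $Q$ changes by $O(d|\log d|)$ between the shock and the angle where $M=d$. At that angle $w=u_\infty+o(1)$, and $w$ increases towards the cone. Hence $Q\ge u_\infty-o(1)$ everywhere, and the flow is supersonic.
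\end{proof}

Let $\zeta$ solve $v\zeta'+w\zeta=h$ with $\zeta(\theta_s)=0$, and let $t$ solve $vt'=w$ with $t(\theta_s)=0$. Then $e^{2t}\varrho v\sin\theta$ is constant, so $e^{-t}$ is comparable to $x^{1/2}$. By \eqref{H}, $e^tH$ is bounded. Thus $v\zeta'=O(x^{1/2})$. Differentiating the equation once, we obtain
\begin{equation}\label{zb}
\zeta(\theta_c)=h_c/w_c,\qquad \zeta'=O(x^{-1/2}),\qquad \zeta''=O(x^{-3/2}).
\end{equation}

\subsection{The S-Condition}

We denote first variations by a dot. A displacement $\sigma(\vp)$ of the shock angle gives $\dot S=S_*\sigma(\vp)$, where $S_*=[u]^2\cot\theta_s/h_s$ by \eqref{pr}. The linearized problem consists of the linearization of \eqref{def}, the equations
\[
\p_\theta\dot w=\dot v,\qquad \p_\theta(\dot z\sin\theta)-\p_\vp\dot v=\zeta'\p_\vp\dot S,
\]
and the linearized conditions \eqref{RH}. These conditions say that, at $\theta_s$, we have $\dot w=-[u]\sigma$ and $\dot z\sin\theta_s=-[u]\p_\vp\sigma$, and that $\dot v$ is a fixed multiple of $\sigma$. Hence $\dot z\sin\theta=\p_\vp(\dot w+\zeta\dot S)$.

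For $\sigma=\cos m\vp$, write $\dot w=-F_m(\theta)\cos m\vp$. The linearization of \eqref{def} becomes
\begin{equation}\label{mode}
AF_m''+B_1F_m'+B_0F_m=\frac{m^2}{\sin^2\theta}\,(F_m-S_*\zeta),
\end{equation}
where
\[
B_1=\cot\theta+\frac{Kv}{c^2}\big(2+(\gamma-1)M^2\big),\qquad B_0=1+A+(\gamma-1)\frac{KM^2w}{c^2}>0 .
\]
Such equations go back to \cite{St,FNK}. The Cauchy data at $\theta_s$ do not depend on $m$, and $F_m(\theta_s)=[u]$. Also $F_0=-\p w/\p\theta_s$, so that $\Theta'=-F_0'(\theta_c)/(2w_c)$. The analogue of the S-Condition of \cite{CY} is that no $F_m$ satisfies the additional condition $F_m'(\theta_c)=0$.

\begin{lemma}\label{LS}
If the background solution is supersonic up to the cone, then $\Theta'(\theta_s)>0$. For every weak background solution and every $m\ge0$,
\[
F_m'<0,\qquad F_m>S_*\zeta\qquad\text{on }[\theta_c,\theta_s].
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Since $w\ge w_s=u_-\cot\theta_s$ and $h\le h_s+u_+^2/2$, the equation for $\zeta$ gives $0\le\zeta\le(h_s+u_+^2/2)/w_s$. By \eqref{pr},
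\begin{equation}\label{margin}
S_*\zeta\le\frac{[u]^2(h_s+u_+^2/2)}{h_su_-}=\frac{(\gamma+1)u_+[u]^2}{2c_s^2}=A_s[u]<[u].
\end{equation}

\emph{Step 2.} Let $m=0$ and $Q\ge c$. Put $b=-vw/c^2\ge0$, and let $\varrho J$ be the variation of $\varrho v$. Linearizing $(\varrho v\sin\theta)'=-2\varrho w\sin\theta$ gives
\[
AF_0'=-J-bF_0,\qquad
(\varrho J\sin\theta)'+\frac{2b}A\,\varrho J\sin\theta=\frac{2\varrho\sin\theta}{A}\Big(1-\frac{Q^2}{c^2}\Big)F_0 .
\]
Differentiate the jump condition $\rho v\sin\theta=\rho_\infty v_\infty\sin\theta$ with respect to the shock angle, using the conservation of mass on both sides. This shows that the variation of $\rho v$ at $\theta_s$ is $2(\rho-\rho_\infty)w$. It also equals $\rho J+\frac\gamma{\gamma-1}\rho u_+S_*$. Therefore
\[
J(\theta_s)=[u]\cot\theta_s\Big(2-\frac{\gamma u_+[u]}{c_s^2}\Big)=[u]\cot\theta_s\Big(1+\frac{p_\infty}{p_s}\Big)>0 .
\]
The system above keeps $F_0$ and $J$ positive as $\theta$ decreases. Thus $F_0'<0$ on $[\theta_c,\theta_s]$, and $\Theta'>0$.

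\emph{Step 3.} In an interval of shock angles on which $\Theta'>0$, the property that $F_0'<0$ on $[\theta_c,\theta_s]$ is open. It is also closed. Indeed, at a limit angle we have $F_0'\le0$, hence $F_0\ge[u]$. With $\mu=\exp\int B_1/A$, this gives $(\mu F_0')'<0$, while $F_0'(\theta_c)=-2w_c\Theta'<0$. By Step 2, the property holds for all weak background solutions.

\emph{Step 4.} For $m\ge1$, write $F_m=NF_0$. Then $N(\theta_s)=1$, $N'(\theta_s)=0$, and
\[
(\mu F_0^2N')'=\frac{m^2\mu F_0}{A\sin^2\theta}\,(NF_0-S_*\zeta).
\]
By \eqref{margin} and $F_0\ge[u]$, the right-hand side is positive as long as $N>A_s$. Hence $N'\le0$ and $N\ge1$ on $[\theta_c,\theta_s]$, and both assertions follow.
\end{proof}

\subsection{The First-Order Flow}

The linearized slip condition is $\dot v(\theta_c)=2w_c\dot\beta$. It is satisfied by $\sigma=\sum_m\sigma_m\cos m\vp$ with $\sigma_m=-2w_c\beta_m/F_m'(\theta_c)$. Since $x=\theta-\theta_c-\e\dot\beta+O(\e^2)$, this solution reads, in the coordinates $(x,\vp)$,
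\begin{gather*}
\psi_1=\sigma-\dot\beta,\qquad S_1=S_*\sigma,\qquad w_1=\dot w+v_b\dot\beta,\\
V_1=(v_1,z_1)=\Big(\p_xw_1,\ \frac{\p_\vp(w_1+\zeta_bS_1)}{\sin(\theta_c+x)}\Big),\qquad p_1=-\rho_b(w_bw_1+v_bv_1+h_bS_1).
\end{gather*}
These functions and the background solution extend smoothly a little beyond $x=\ell$. By \eqref{zb}, $P_1=p_1(0,\cdot)$ has the multipliers
\begin{equation}\label{pim}
\pi_m=-2\rho_cw_c^2\,\frac{F_m(\theta_c)-S_*\zeta_b(\theta_c)}{F_m'(\theta_c)}>0,
\end{equation}
and $z_0:=z_1(0,\cdot)=-P_1'/(\rho_cw_c\sin\theta_c)$. From (M), \eqref{zb}, and \eqref{mode}, we have $v_1\in C^{1,1/2}$ and, for $0\le\vp\le\pi/n$,
\begin{equation}\label{V1}
\begin{gathered}
C^{-1}s\le z_0\le Cs,\qquad |v_1|\le Cx,\qquad |\p_x^2v_1|\le Cx^{-1/2},\\
|\p_x^j(z_1-z_0)|\le Csx^{1/2-j}\qquad(j=0,1,2).
\end{gathered}
\end{equation}

\section{An Iteration Mapping for a Porous Cone}

We regularize the problem with a parameter $\delta>0$. The slip condition is replaced by the suction condition
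\begin{equation}\label{suc}
v=v^\delta(\vp):=v_b(\delta)+\e v_1(\delta,\vp)\qquad\text{on }x=\delta .
\end{equation}
In the last argument of $\mathcal V$ and $\mathcal S$, we replace $\psi'$ by its convolution with an even mollifier of width $\delta$. The resulting functions of $\vp$ are denoted by $v^\psi$ and $S^\psi$. By \eqref{RHs}, the mollifier does not affect the linearized problem. The equations \eqref{con} are not changed.

\subsection{The Iteration Set}

We fix $\alpha=3/4$ and $\kappa=1/100$, and use the weights
\[
s=|\sin n\vp|,\qquad R=x+s,\qquad q=x+\e s .
\]
A small number $\eta>0$ is fixed first, and $x_0=\eta^2$. Then $\e,\delta\le\e_0$, with $\e_0$ small depending on $\eta$. Constants are independent of $\e$ and $\delta$ unless we say otherwise. The constant $C_0$ and those in $O(\eta)$ are also independent of $\eta$.

Let $\mathcal X$ be the space of pairs $Y=(U,\xi)$, with $U=(U^x,U^\vp)\in C^1([\delta,\ell]\times\mathbf S^1)$ and $\xi\in C^2(\mathbf S^1)$, subject to the following conditions. All functions are $2\pi/n$-periodic in $\vp$; $U^x$ and $\xi$ are even; $U^\vp$ is odd; and $U^x=0$ on $x=\delta$. Define
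\[
\|Y\|_*=\sup\frac{|U^x|}{R}+\sup\frac{|U^\vp|}{s}+\|\xi\|_{C^2}.
\]
For $\|Y\|_*\le\eta$, set
\[
\psi=\ell+\e(\psi_1+\xi),\qquad V=V_b+\e(V_1+U)\quad\text{in }\Omega=\{\delta\le x\le\psi(\vp)\}.
\]
Here $U$ is carried to $\Omega$ by $x\mapsto x+\chi(x)(\psi-\ell)$, where $\chi$ is a fixed smooth function with $\chi=0$ on $[0,\ell/2]$ and $\chi(\ell)=1$. Streamlines do not cross the meridians $s=0$. By symmetry, we may work in the sector $\Sigma=\Omega\cap\{0\le\vp\le\pi/n\}$. From \eqref{V1} and \eqref{RHs},
\begin{equation}\label{boot}
\begin{gathered}
|v-v_b|\le C_0\e x+\eta\e s,\qquad |z|\le C_0\e s,\qquad |(S^\psi)'|\le C\e s,\\
z=\e z_0\,(1+O(\eta))\qquad\text{for }x\le x_0 .
\end{gathered}
\end{equation}
Since $v_b\le-x/C_0$, we have $v<0$ for $x\ge x_0$. Considering $x\le x_0$ and $x\ge x_0$ separately, we obtain
\begin{equation}\label{lyap}
D_V(x-\vp)\le-q/C_0,\qquad |V|\le C_0q\qquad\text{in }\Sigma .
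\end{equation}

\subsection{The Transported Quantities}

Let $\tau$ be the time along streamlines. Since $v^\delta<0$, \eqref{lyap} shows that each point of $\Omega$ lies on a streamline that leaves the shock-front transversally, at a \emph{foot point} $\vp=a$. It also shows that $\int q\,d\tau\le C$ on every streamline. Hence we can solve successively
\begin{equation}\label{tr}
D_Vw=|V|^2,\qquad D_V\zeta+w\zeta=h,\qquad D_V(\Lambda/\varrho)=2w\Lambda/\varrho
\end{equation}
in $C^1(\Omega)$, with the data $w=w_\infty$, $\zeta=0$, and $\Lambda=(S^\psi)'/(Gv-z\psi')$ on the shock-front. Since $D_V(w-w_b)=v(v-v_b)+z^2=O(\e q)$, we have
\begin{equation}\label{wb}
|w-w_b|\le C\e .
\end{equation}
In particular, $w$, $h$, and $c-|V|$ have positive lower bounds, and $0\le\zeta\le C$.

\subsection{The New Cross-Flow and the New Shock-Front}

We determine a field $\tilde V=(\tilde v,\tilde z)$, with the symmetries of $V$, and a constant $\lambda$ from
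\begin{equation}\label{ell}
\begin{gathered}
\curl\tilde V=(h-w\zeta)\Lambda,\qquad
\di\tilde V-c^{-2}\langle D_V\tilde V,V\rangle=-w(2-c^{-2}|V|^2)+\lambda,\\
\tilde v=v^\delta\ \text{ on }x=\delta,\qquad \tilde v=v^\psi\ \text{ on }x=\psi .
\end{gathered}
\end{equation}
A solution of the homogeneous problem has zero circulation by symmetry, so it is a gradient. Its potential solves an elliptic equation with constant right-hand side $\lambda$, no zeroth-order term, and homogeneous oblique boundary conditions. Hopf's lemma gives $\lambda=0$ and $\tilde V=0$. Problem \eqref{ell} can be deformed through elliptic problems to the Cauchy--Riemann system on a flat cylinder, which is uniquely solvable by Fourier series. So it has index zero, and it has a unique solution $\tilde V\in C^{1,\alpha}$.

As in \cite{CY}, the profile of the new shock-front comes from the jump conditions and its position from the solvability condition:
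\[
\tilde\psi'=-G\,\frac{\tilde z-z_\infty}{\tilde v-v_\infty}\Big|_{x=\psi},\qquad \int_{\mathbf S^1}\tilde\psi=\int_{\mathbf S^1}\psi+\lambda .
\]
The prescribed derivative is odd, so $\tilde\psi$ is periodic. We define
\[
\T_\e Y=\big(\e^{-1}(\tilde V-V_b)-V_1,\ \e^{-1}(\tilde\psi-\ell)-\psi_1\big)\in\mathcal X\cap(C^{1,\alpha}\times C^{2,\alpha}).
\]

\subsection{Properties of the Mapping}

\begin{lemma}\label{Lfix}
A fixed point of $\T_\e$ gives a solution of \eqref{cl}, \eqref{suc}, and the mollified conditions \eqref{RH}, with
\begin{equation}\label{dS}
dS=\Lambda\,(Gv\,d\vp-z\,dx),\qquad \omega=(h-w\zeta)\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
We have $\lambda=0$, so $\di(\varrho V)=-2\varrho w$. Then \eqref{tr} gives $\di(\Lambda V)=0$. Thus the $1$-form in \eqref{dS} is closed, and it restricts to $dS^\psi$ on the shock-front. This defines $S$, with $D_VS=0$ and $d\zeta\wedge dS=\Lambda(D_V\zeta)\,\vol=d\bar V$. So $\bar V-\zeta\,dS$ is closed. On the shock-front it restricts to $dw_\infty$, by the equation for $\psi'$. Its primitive solves the same transport problem as $w$, and hence equals $w$.
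\end{proof}

\begin{lemma}\label{Lcomp}
Fix $\delta$ and $L>0$, and let $\mathcal O=\{\|Y\|_*<\eta,\ \|Y\|_{\mathcal X}<L\}$. Then $(\e,Y)\mapsto\T_\e Y$ extends to a continuous compact mapping $[0,\e_0]\times\overline{\mathcal O}\to\mathcal X$. The operator $\T_0$ is linear, and $I-\T_0$ is injective.
\end{lemma}

\begin{proof}
Constants here may depend on $\delta$ and $L$. The transit times are bounded. So $(w,\zeta,\Lambda)$ is bounded in $C^1$, and it depends continuously on $(\e,Y)$ in $C^0$, hence in $C^\alpha$. The remaining steps in the definition of $\T_\e$ depend smoothly on their data in H\"older spaces. This gives continuity and compactness for $\e$ bounded away from zero.

The coefficients and data of \eqref{tr} differ from those of the background solution by $O(\e)$ in $C^1$. Hence $\e^{-1}(w-w_b,\zeta-\zeta_b,\Lambda)$ is bounded in $C^1$. It differs from the solution of the linearized transport problem by $O(\e)$ in $C^0$, and so by $O(\e^{1-\alpha})$ in $C^\alpha$. Therefore, as $\e\to0$, $\T_\e$ converges in $C^{1,\alpha}\times C^{2,\alpha}$, uniformly on $\overline{\mathcal O}$, to the mapping $\T_0$ obtained by linearizing each step. This mapping is linear, because $(V_1,\psi_1)$ solves the linearized problem, including \eqref{suc}.

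A fixed point $(U,\xi)$ of $\T_0$ solves the problem of \S2.5 with $\sigma=\xi$, and $U^x=0$ on $x=\delta$. Each Fourier coefficient $\xi_m$ thus satisfies $\xi_mF_m'(\theta_c+\delta)=0$. By Lemma \ref{LS}, $\xi=0$ and $U=0$.
\end{proof}

\section{Uniform Estimates of the Fixed Points}

In this section, $\e>0$ and $Y$ is any fixed point of $\T_\e$ with $\|Y\|_*\le\eta$. We write $(\hat V,\hat w,\hat S)=\e^{-1}(V-V_b,w-w_b,S-S_b)$. By the choice of $\vp$, the number $G_0=G(0,\vp)$ is constant. We put $y=G_0\vp$, and $B_r(X)$ denotes a Euclidean disc in the $(x,y)$-plane.

\subsection{Estimates along Streamlines}

Define $t$ by $D_Vt=w$, with $t=0$ on the shock-front. It is comparable to the time $\tau$ elapsed since the shock-front.

\begin{lemma}\label{Lstr}
If a point with values $(x',t')$ precedes a point with values $(x,t)$ on a streamline, then
\begin{equation}\label{two}
\big|\log(x'/x)-2(t-t')\big|\le C_0\eta\,(t-t')+C .
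\end{equation}
Moreover,
\begin{gather}
C^{-1}x^{-1/2+\kappa}\le e^t\le Cx^{-1/2-\kappa},\qquad s(a)\le Csx^{-\kappa},\label{et}\\
|\Lambda|\le C\e s(a)e^{2t},\qquad |h-w\zeta|\le C(e^{-t}+\e^2s^2),\label{La}\\
|\omega|\le C\e s\,\big(x^{-1/2-3\kappa}+\e^2s^2x^{-1-3\kappa}\big),\label{om}\\
|\nabla\hat w|+|\nabla\hat S|\le C\big(R+sq\,x^{-1-3\kappa}\big).\label{gw}
\end{gather}
\end{lemma}

\begin{proof}
A streamline spends a bounded time in $\{x\ge x_0\}$ and does not return there. For $x\le x_0$ and $0<\vp<\pi/n$, consider the flux
\[
\Psi(x,\vp)=\int_\delta^x\varrho z\,dx'+\delta\varrho_c\e z_0=\varrho_c\e z_0\,x\,(1+O(\eta)).
\]
The conservation of mass reads $\p_x(\varrho Gv)+\p_\vp(\varrho z)=-2\varrho Gw$. When we use it to compute $\p_\vp\Psi$, the terms containing $v(x,\vp)$ cancel in $D_V\Psi$. Since $v^\delta=-2w_c\delta(1+O(\eta))$, we get
\[
D_V\Psi=\frac zG\Big((\varrho Gv)|_{x=\delta}-2\int_\delta^x\varrho Gw\,dx'+O(\e\delta)\Big)=-2w\Psi\,(1+O(\eta)).
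\]
Also $|D_V\log z_0|+|D_V\log s|\le C_0\e$. Integrating $D_V\log(\Psi/z_0)$ gives \eqref{two}, which extends to $s=0$ by continuity. For small $\eta$ and $\e$, \eqref{et} follows.

The first bound in \eqref{La} holds because $e^{-2t}\Lambda/\varrho$ is constant on streamlines. At a preceding point, $|V|^2\le C(e^{-2t'}+\e^2s^2e^{C\e(t-t')})$. Integrating \eqref{H} then gives the second bound. Finally, \eqref{om} and \eqref{gw} follow from \eqref{dS} and $\nabla\hat w=\hat V-\zeta\nabla\hat S$.
\end{proof}

\subsection{Estimates outside the Layer}

For $X=(x,\vp)\in\Omega$, let $B_X=\Omega\cap B_{x/4}(X)$.

\begin{lemma}\label{Lloc}
Let $0<\mu\le1$. There is $C_\mu$ such that:
\begin{itemize}
\item[(a)] if $x\ge\mu\e s$, then $x^\alpha[U]_{\alpha,B_X}\le C_\mu R$;
\item[(b)] if $x\ge\mu s$, then $|\nabla U(X)|+x^\alpha[\nabla U]_{\alpha,B_X}\le C_\mu$.
\end{itemize}
Moreover, $\|\xi\|_{C^{2,\alpha}}\le C$. The number $\e_0$ does not depend on $\mu$.
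\end{lemma}

\begin{proof}
By \eqref{V1}, $V_1$ satisfies (a) and (b), so it suffices to estimate $\hat V$. Constants in Steps 1 and 2 may depend on $\mu$.

\emph{Step 1.} Subtract the background equations from \eqref{def} and $\curl V=\omega$. This gives an elliptic system for $\hat V$ whose principal coefficients are within $O(\e)$ of fixed smooth ones. By \eqref{wb} and \eqref{om}, its right-hand side is $O(1+Rx^{-1/2-3\kappa})$ on $\Omega\cap B_{x/2}(X)$, where also $|\hat V|\le CR$. The boundary values of $\hat v$ are bounded in $C^1$. Scaling by $x$, the $W^{1,8}$ estimate of Lemma \ref{A1} and Morrey's embedding give (a).

\emph{Step 2.} Let $N=\e+\|S^\psi-S_b\|_{C^{1,\alpha}}$. We claim that
\begin{equation}\label{omH}
x^\alpha[\omega]_{\alpha,B_X}\le CN\qquad\text{if }x\ge\mu s .
\end{equation}
Since $\omega$ is odd across the meridians $s=0$, we may work in $\Sigma$. By \eqref{two}, the points preceding a point of $B_X$ satisfy $x'\ge C^{-1}xe^{t-t'}$ and $x'\ge C^{-1}s'$. So $|V|$ is comparable to $x'$ there. By \eqref{lyap}, we can parametrize streamlines by $x-\vp$, whose level lines are uniformly transversal to $V$.

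Take two points of $B_X$ on one level line, at distance $d$. The field $e^{2t}\varrho V$ is divergence free. By \eqref{et}, its length lies between $C^{-1}x^{2\kappa}$ and $Cx^{-2\kappa}$ in the tube between the two backward streamlines. Hence corresponding points of these streamlines, as well as their foot points, are at distance at most $\Delta=Cdx^{-4\kappa}$.

Suppose first that $\Delta/x$ is small. By Step 1 and \eqref{gw}, the values of $w$, $h$, $|V|^2$, and $D_V(x-\vp)$ at corresponding points have relative difference $O((\Delta/x')^\alpha)$. We have
\[
t=\int w\,d\tau,\qquad e^t\zeta=\int e^{t'}h\,d\tau,\qquad e^tH=H|_{t=0}-\int e^{t'}(\tfrac12w+\zeta)|V|^2d\tau,
\]
together with $\int(x/x')^\alpha d\tau\le C$ and $\int e^{t'}|V|^2d\tau\le C$. It follows in turn that $t$, $\zeta$, and the bounded function $e^t(h-w\zeta)$ differ by $O((\Delta/x)^\alpha)$ at the two points. Now
\[
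\omega=(\Lambda/\varrho)|_{t=0}\cdot\varrho e^t\cdot e^t(h-w\zeta).
\]
The first factor is $O(\e x^{1-\kappa})$, and as a function of $a$ it has $C^\alpha$ norm $O(N)$. So the two values of $\omega$ differ by at most
\[
CNx^{-1/2-\kappa}(x^{1-\kappa}+x^\alpha)(\Delta/x)^\alpha\le CNx^{1/4-4\kappa}(d/x)^\alpha .
\]
If $\Delta/x$ is not small, then $d/x\ge C^{-1}x^{4\kappa}$, and the bound $|\omega|\le C\e x^{1/2-3\kappa}$ suffices. Along a single streamline, $t$ and $e^tH$ have bounded $\tau$-derivatives, so the required bound follows directly from the formula for $\omega$. This proves \eqref{omH}.

\emph{Step 3.} The number $N'=\|\xi\|_{C^{2,\alpha}}$ is finite. By \eqref{RHs}, both $N/\e$ and the $C^{1,\alpha}$ norm of $\hat v$ on the shock-front are at most $C(1+\e N')$. The Schauder estimate of Lemma \ref{A1}, with \eqref{omH} and \eqref{gw}, gives (b) with the bound $C_\mu(1+\e N')$. Apply this near the shock-front with $\mu=\ell/2$. The equation for $\psi'$ in \eqref{RH} then yields $N'\le C(1+\e N')$, so $N'\le C$.
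\end{proof}

\subsection{The Pressure inside the Layer}

Let $X'=(\delta,\vp')$ with $0<\vp'<\pi/n$, and put $r=\e z_0(\vp')$. We use the scaled variables
\begin{equation}\label{sc}
(\check x,\check y)=\frac{(x-\delta,\,y-y')}{r},\qquad \check z=\frac zr,\qquad \check p=\frac{p-p(X')}{r^2}.
\end{equation}
Let $B_j^+$ be the half-disc of radius $j$ in $\{\check x>0\}$. On $B_3^+$ we have $\frac12\le\check z\le2$ and $|k|\le C$, by \eqref{boot}.

\begin{lemma}\label{Lwall}
There are $l>2$ and $\mu_0>0$ such that, if $\delta\le\mu_0r$, then
\[
\|k\|_{W^{1,l}(B_2^+)}+\|\check p\|_{W^{1,l}(B_2^+)}\le C .
\]
\end{lemma}

\begin{proof}
All gradients are taken in the scaled variables. System \eqref{pk} gives
\begin{equation}\label{pks}
(\p_{\check y}\check p,\,-\p_{\check x}\check p)=\rho\check z^2\nabla k+\rho w\check z\,(1,-k)+O(r)\big(1+|\nabla k|+|\nabla\check p|\big).
\end{equation}
The function $k_*=k-v^\delta/z$ vanishes on $\check x=0$. By \eqref{gz},
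\[
|\nabla(k-k_*)|\le C\frac\delta r\big(1+|\omega|+|\nabla k|+|\nabla\check p|\big).
\]
Since $\delta\le x$ and $r\check x\le x$, \eqref{om} gives $(\delta/r)|\omega|\le C(1+\check x^{-3\kappa})$, which is bounded in $L^8(B_3^+)$. For small $\mu_0$ and $\e$, we can therefore write
\[
(\p_{\check y}\check p,\,-\p_{\check x}\check p)=\mathbb A\nabla k_*+g,
\]
where $\mathbb A$ is a measurable, bounded, uniformly positive matrix and $\|g\|_{L^8}\le C$. The left-hand side is divergence free. Lemma \ref{A2} bounds $\nabla k_*$ in $L^l(B_2^+)$, and the bounds for $\nabla\check p$ and $\nabla k$ follow.
\end{proof}

\subsection{A Cauchy--Riemann System for the Velocity}

We extend $U^x$ oddly and $U^\vp$ evenly across $x=\delta$, and put $Z=U^x-iU^\vp$. In the bounds below, the weights are extended evenly. Let $O$ denote either corner $(\delta,0)$ or $(\delta,\pi/n)$ of $\Sigma$.

\begin{lemma}\label{LCR}
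In $|x-\delta|<\ell/4$, in the sense of distributions,
\[
(\p_x+i\p_y)Z=f_1-if_2+\p_xg_1+\p_yg_2,
\]
where $f_1,f_2$ are real and
\[
|f_1|\le C,\qquad |f_2|\le Csx^{-1/2-3\kappa},\qquad |g_1|+|g_2|\le C\big(qR+\e s\,\mathbf 1_{\{x<s^2\}}\big).
\]
There is a constant $f_O$ such that $|f_1-f_O|\le CR^{1/2}$ on $\{x\ge s^2\}$ near $O$.
\end{lemma}

\begin{proof}
Put $\tilde G=G/G_0=1+O(x)$. It differs from its background value by $O(\e x)$. Put $\tilde\varrho=\varrho\,(E-w^2/2)^{-1/(\gamma-1)}$, a smooth function of $(w,V)$ equal to $1+O(|V|^2)$. Since $D_Vw=|V|^2$, the conservation of mass becomes
\[
\p_x(\tilde G\tilde\varrho v)+\p_y(\tilde\varrho z)=-\tilde G\tilde\varrho w\Big(2-\frac{|V|^2}{(\gamma-1)(E-w^2/2)}\Big).
\]
Also $\p_x(\tilde Gz)-\p_yv=\tilde G\omega$. Subtract the background equations and use $|\hat V|\le CR$ and \eqref{wb}. We obtain
\begin{align}
\p_x\hat v+\p_y\hat z&=-2\hat w+O(R)+\p_xO(qR)+\p_yO(qR),\label{dv}\\
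\p_x\hat z-\p_y\hat v&=\tilde G\omega/\e+\p_xO(qR).\notag
\end{align}

Let $\mathcal E=\{e^{-t}<\e^2s^2,\ x<\e^4s^4\}$. Outside $\mathcal E$, Lemma \ref{Lstr} gives $|\omega|\le C\e sx^{-1/2-3\kappa}$. On $\mathcal E$, by \eqref{La} and $\p_xS=-\Lambda z$,
\[
|\omega|\le C\e^2s^2|\Lambda|\le C\e s\,|\p_xS| .
\]
For $s\ne0$, the segment $\{\delta\le x\le x_0\}$ at fixed $\vp$ is transversal to $V$. So the foot point is monotone along it, and $\int_\delta^{x_0}|\p_xS|\,dx\le\int|(S^\psi)'|\le C\e$. Hence
\[
W=-\frac1\e\int_x^{x_0}\tilde G\omega\mathbf 1_{\mathcal E}\,dx'
\qquad\text{satisfies}\qquad |W|\le C\e s\,\mathbf 1_{\{x<s^2\}},
\]
and the contribution of $\mathcal E$ to $\tilde G\omega/\e$ is $\p_xW$.

For $V_1$, the function $\p_xv_1+\p_yz_1$ is bounded in $C^{1/2}$, and $\p_xz_1-\p_yv_1=O(sx^{-1/2})$. This gives the equation for $U$ in $x>\delta$. In \eqref{dv}, we subtract from the term $O(qR)$ under $\p_x$ its value on $x=\delta$. This changes neither its derivative nor its bound, and the reflection then creates no measure on $x=\delta$.

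Finally, \eqref{gw} gives $|\nabla\hat w|\le Cx^{-3\kappa}$ on $\{x\ge s^2\}$. Integrate at fixed $x$ to the meridian through $O$, and then along that meridian. We get $|\hat w-\hat w(O)|\le CR^{1-6\kappa}$, which proves the last assertion.
\end{proof}

\subsection{Improvement of the Bound}

\begin{proposition}\label{P}
For every $\eta'>0$ there is $\e'>0$ such that $\|Y\|_*\le\eta'$ whenever $\e,\delta\le\e'$.
\end{proposition}

\begin{proof}
Take any sequence of fixed points with $\|Y\|_*\le\eta$ and $\e,\delta\to0$. It suffices to show that $\|Y\|_*\to0$ along a subsequence. We omit the index.

\emph{Step 1: Away from the cone.} Since $s\le1$, Lemma \ref{Lloc}(b) with $\mu=x_1$ bounds $U$ in $C^{1,\alpha}(\{x\ge x_1\})$ for each small $x_1>0$. So we may assume that $U$ converges in $C^1$ on these sets and that $\xi$ converges in $C^2$. Passing to the limit in \eqref{tr}, \eqref{ell}, and \eqref{RH}, we see that the limit solves the problem of \S2.5 with $\sigma=\lim\xi$. Integrating \eqref{dv} over $[\delta,x]\times\mathbf S^1$ against $\cos m\vp$ gives
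\[
\Big|\int U^x(x,\vp)\cos m\vp\,d\vp\Big|\le C_m(x+\e).
\]
Thus the Fourier coefficients of $\lim\xi$ satisfy $\xi_mF_m'(\theta_c)=0$. By Lemma \ref{LS}, the limit is zero. As $U$ is bounded, also $U\to0$ in $L^{3/2}$.

\emph{Step 2: Mean values.} Let $\|\cdot\|_{X',r}$ be the $L^{3/2}$ mean over $B_r(X')$, and let $r_0>0$ be small and fixed. We claim that, uniformly in $X'=(\delta,\vp)$,
\begin{equation}\label{mean}
\|Z\|_{X',r}=o(r+s)\qquad\text{for }\ \delta+\e s\le r\le r_0 .
\end{equation}

First let $X'=O$. The set $\{x<s^2\}$ occupies a fraction $O(r)$ of $B_r(O)$, and $\frac32(\frac12+3\kappa)<1$. So Lemma \ref{LCR} gives
\[
\|f_1-f_O\|_{O,r}+\|f_2\|_{O,r}+r^{-1}\|(g_1,g_2)\|_{O,r}\le Cr^{1/3}\qquad(\delta\le r\le r_0).
\]
Fix $r_1\le r_0$. Testing the equation with a bump function on $B_{r_1}(O)$ gives $|f_O|\le Cr_1^{-1}\|Z\|_{O,r_1}+Cr_1^{1/3}$. The function $Z-f_O(x-\delta)$ is odd under the point reflection in $O$. We apply \eqref{odd} to it and sum over dyadic radii:
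\[
r^{-1}\|Z\|_{O,r}\le Cr_1^{-1}\|Z\|_{O,r_1}+Cr_1^{1/3}\qquad(\delta\le r\le r_1).
\]
Since $Z\to0$ in $L^{3/2}$ and $r_1$ is arbitrary, \eqref{mean} holds at $O$.

For general $X'$, fix a small $\vartheta>0$. If $r\ge\vartheta s$, then $B_r(X')$ lies in a disc of radius $Cr/\vartheta$ about the nearest corner, and \eqref{mean} follows from the corner case and Step 1. If $\delta+\e s\le r\le\vartheta s$, then $q\le Cr$ on $B_r(X')$, so
\[
r\|(f_1,f_2)\|_{X',r}+\|(g_1,g_2)\|_{X',r}\le C(r+sr^{1/2-3\kappa})\le Cs\,(r/s)^{1/3}.
\]
Summing \eqref{gen} over dyadic radii gives $\|Z\|_{X',r}\le C\|Z\|_{X',\vartheta s}+C\vartheta^{1/3}s$. As $\vartheta$ is arbitrary, \eqref{mean} follows.

\emph{Step 3: Outside the layer.} Fix $\mu>0$. If $x\ge\mu\e s$, the mean of $|U|$ over $B_X$ is $o(R)$, by Step 1 and \eqref{mean} with $r=2q$. Interpolating with Lemma \ref{Lloc}, we get $|U|=o(R)$ on $\{x\ge\mu\e s\}$ and $|\nabla U|=o(1)$ on $\{x\ge s\}$. Now $U^\vp$ vanishes on $s=0$, and $R\le2s$ on $\{x\le s\}$. Hence
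\begin{equation}\label{out}
\sup_{x\ge\mu\e s}\Big(\frac{|U^x|}R+\frac{|U^\vp|}s\Big)\to0\qquad\text{for every }\mu>0 .
\end{equation}

\emph{Step 4: Inside the layer.} Consider any sequence of points $X=(x,\vp)\in\Sigma$ with $x/(\e s)\to0$. Use the variables \eqref{sc} centered at $(\delta,\vp)$. Then $\delta/r\to0$, and $X$ tends to the origin. By \eqref{mean} and \eqref{V1}, $V/r\to(-2w_c\check x,1)$ boundedly and in measure on $B_2^+$. By Lemma \ref{Lwall}, we may assume that $k$ and $\check p$ converge weakly in $W^{1,l}$, and so uniformly. Passing to the limit in \eqref{pks}, we find
\[
k\to-2w_c\check x,\qquad \check p(0,\check y)\to-\rho_cw_c\check y .
\]
In particular, $k(X)\to0$, that is, $U^x(X)=o(s)$. Together with \eqref{out}, this proves $\sup|U^x|/R\to0$.

Let $d=\limsup\,\sup_\Sigma|U^\vp|/z_0$, and suppose that $d>0$. Choose points $X$ along which this value is approached. By \eqref{out}, they satisfy $x/(\e s)\to0$. Follow the streamline backward from $X$ over $-1\le\check y\le0$. Since $d\check x/d\check y=(1+o(1))k$, Gronwall's inequality shows that $\check x\to0$ and $k\to0$ uniformly on this arc.

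On the arc, $S$ is constant and $D_V(\frac12|V|^2+h)=-w|V|^2$. Dividing by $r^2$ and using $dh=dp/\rho$ and the limit of $\check p$, we obtain
\[
\tfrac12\check z(\check y)^2-\tfrac12\check z(0)^2=w_c\int_0^{\check y}(1-\check z)\,d\check y'+o(1).
\]
Thus a subsequence of $\check z$ converges uniformly on the arc to a solution of $\check z\check z'=w_c(1-\check z)$ with $\frac12\le\check z\le2$. This solution satisfies $|\check z(0)-1|\le e^{-w_c/2}|\check z(-1)-1|$. Since $\check z-1=U^\vp/z_0+o(1)$, we get $d\le e^{-w_c/2}d$, a contradiction. Hence $d=0$, and $\|Y\|_*\to0$.
\end{proof}

\section{Proof of the Main Theorems}

\subsection{Existence for the Porous Cone}

Decrease $\e_0$ so that Proposition \ref{P} holds with $\eta'=\eta/2$ and $\e'=\e_0$. Fix $\delta\le\e_0$. By Lemma \ref{Lloc} with $\mu=\delta$, there is $L=L(\delta)$ such that all fixed points with $\|Y\|_*\le\eta$ satisfy $\|Y\|_{\mathcal X}<L$. So $\T_\e$ has no fixed point on $\p\mathcal O$ for $0\le\e\le\e_0$. By Lemma \ref{Lcomp} and the homotopy invariance of the Leray--Schauder degree \cite{De},
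\[
\deg(I-\T_\e,\mathcal O,0)=\deg(I-\T_0,\mathcal O,0)=\pm1 .
\]
Hence $\T_\e$ has a fixed point in $\mathcal O$ for all $\e,\delta\in(0,\e_0]$.

\subsection{Proof of Theorem \ref{T1}}

\emph{Step 1.} Fix $\e$ and let $\delta\to0$. By Lemma \ref{Lloc}, along a subsequence, $\psi$ converges in $C^2$ to a $C^{2,\alpha}$ function, and $V$ converges in $C^1$ on each set $\{x\ge x_1\}$. By \eqref{two}, backward streamlines from such a set stay in $\{x\ge x_1/C\}$. So $w$, $\zeta$, and $S$ converge in $C^1$ there as well. By Lemmas \ref{Lcl} and \ref{Lfix}, the limit solves \eqref{con} and the exact conditions \eqref{RH}. The entropy condition holds because the shock is close to the background one. The estimates of Lemmas \ref{Lstr} and \ref{Lwall} and of Proposition \ref{P} pass to the limit, with $\delta=0$.

\emph{Step 2.} On $x=\delta$ we had $k=O(\delta/r)$. Hence Lemma \ref{Lwall} gives, in the limit,
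\begin{equation}\label{last}
|v|\le C\e s\Big(\frac{x}{\e s}\Big)^{1-2/l},\qquad |p(x,\vp)-p(\e z_0,\vp)|\le C\e^2s^2\qquad(x\le\e z_0).
\end{equation}
It also shows that $p$ is continuous up to $x=0$ where $s\neq0$. On $\{x\ge\e z_0\}$, we have $|V|\le Cx$ and, by \eqref{gw},
\begin{equation}\label{last2}
|\nabla\hat w|+|\nabla\hat S|\le Cx^{-3\kappa}.
\end{equation}
So $w$, $S$, $V$, and hence $p$ have limits at the two corners from within this set. With \eqref{last}, this proves (i).

\emph{Step 3.} Proposition \ref{P} gives the expansions of $\psi$ and $V$. The transport equations then show that $(\hat w,\hat S)\to(w_1,S_1)$ as $\e\to0$, uniformly on each set $\{x\ge x_1\}$. By \eqref{last2}, the convergence is uniform on $\{x\ge\e z_0\}$. Since $p$ is a smooth function of $(w,V,S)$, its expansion holds there. It extends to $x\le\e z_0$ by \eqref{last}, because $p_b'(0)=0$ and $p_1$ is continuous. This proves (ii).

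\emph{Step 4.} By \eqref{et}, each streamline exists for all $\tau\ge0$, and $x\to0$ along it. In $\{x\le x_0\}$ we have $D_V\vp\ge\e s/C$. So $\vp\to\pi/n$ unless $a=0$.

If a point approaches $(0,\vp)$ with $\vp<\pi/n$, the time its streamline has spent in $\{x\le x_0\}$ tends to infinity. The same inequality then shows that $a\to0$. Hence $S$ tends to its windward value.

Along the streamline with foot point $a$, the entropy equals $S_b+\e S_*\sigma(a)+o(\e)$. The function $\sigma$ is not constant, by (M). Since $\rho=p^{1/\gamma}e^{-S}$ and $p$ is continuous, (iii) follows. \qed

\subsection{Proof of Theorem \ref{T2}}

The cone is $\cos\theta\cos\e+\sin\theta\sin\e\cos\vp=\cos\theta_c$. So $n=1$ and $\dot\beta=\cos\vp$, and (M) holds since $\pi_1>0$. The formula for $S$ holds with $\mathsf s=S_*\sigma_1>0$.

Let $\eta'>0$. By Proposition \ref{P}, for small $\e$ we may use \eqref{boot} and \eqref{two} with $\eta'$ in place of $\eta$. In $\{x\le\eta'^2\}$,
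\[
D_V\log\tan\frac\vp2=\frac{z}{G\sin\vp}=2w_c\nu\e\,(1+O(\eta')).
\]
Elsewhere this derivative is $O(\e)$, and the time spent there is at most $C(\eta')$. By \eqref{two}, $2w_c\tau=(1+O(\eta'))\log(1/x)$ up to an error bounded by $C(\eta')$. Therefore
\[
\Big|\log\frac{\tan(a/2)}{\tan(\vp/2)}-\nu\e\log x\Big|\le C_0\eta'\e|\log x|+C(\eta')\e .
\]
Since $\eta'$ is arbitrary, the theorem follows. \qed

\appendix
\section{Some Facts on Elliptic Systems in the Plane}

The first lemma is a special case of the estimates of Agmon--Douglis--Nirenberg \cite{ADN}. For a real first-order elliptic $2\times2$ system, prescribing one component on the boundary satisfies the complementing condition.

\begin{lemma}\label{A1}
Let $U\in C^1$ solve a uniformly elliptic real $2\times2$ system $A^1\p_xU+A^2\p_yU=f$ in a disc, or in a half-disc with the first component of $U$ equal to $g$ on the flat side. On smaller concentric sets, the following estimates hold.
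\begin{itemize}
\item[(a)] If the $A^j$ are sufficiently close in $L^\infty$ to elliptic coefficients with a given modulus of continuity, then
$\|U\|_{W^{1,8}}\le C(\|U\|_{L^\infty}+\|f\|_{L^8}+\|g\|_{C^1})$.
\item[(b)] If the $A^j$ are bounded in $C^\alpha$, then
$\|U\|_{C^{1,\alpha}}\le C(\|U\|_{L^\infty}+\|f\|_{C^\alpha}+\|g\|_{C^{1,\alpha}})$.
\end{itemize}
\end{lemma}

The second is the theorem of Meyers \cite{Me}, combined with odd reflection.

\begin{lemma}\label{A2}
Let $\mathbb A$ be measurable, bounded, and uniformly positive, not necessarily symmetric. There are $l\in(2,8]$ and $C$, depending only on these bounds, with the following property. Every $k\in H^1(B_3^+)$ that vanishes on the flat side and solves $\di(\mathbb A\nabla k+g)=0$ satisfies
\[
\|\nabla k\|_{L^l(B_2^+)}\le C\big(\|k\|_{L^2(B_3^+)}+\|g\|_{L^l(B_3^+)}\big).
\]
\end{lemma}

The last is a comparison estimate of Campanato type. Here $\|\cdot\|_r$ is the $L^{3/2}$ mean over $B_r(0)$.

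\begin{lemma}
Let $Z,f,g_1,g_2\in L^{3/2}(B_r)$ satisfy $(\p_x+i\p_y)Z=f+\p_xg_1+\p_yg_2$, and let $g=(g_1,g_2)$. Then
\begin{equation}\label{gen}
\|Z\|_{r/2}\le\|Z\|_r+C\big(r\|f\|_r+\|g\|_r\big).
\end{equation}
If also $Z(-X)=-Z(X)$, then
\begin{equation}\label{odd}
\|Z\|_{r/2}\le\tfrac12\|Z\|_r+C\big(r\|f\|_r+\|g\|_r\big).
\end{equation}
\end{lemma}

\begin{proof}
Extend $f$ and $g$ by zero, and let $Z'$ be the solution in the plane given by the Cauchy transform. By the Young and Calder\'on--Zygmund inequalities, $\|Z'\|_r\le C(r\|f\|_r+\|g\|_r)$. The function $\Phi=Z-Z'$ is holomorphic in $B_r$. Since $|\Phi|^{3/2}$ is subharmonic, $\|\Phi\|_{r/2}\le\|\Phi\|_r$, which gives \eqref{gen}.

If $Z$ is odd, replace $\Phi$ and $Z'$ by their odd parts. Then $\Phi/(x+iy)$ is holomorphic. The monotonicity of its circular means gives $\|\Phi\|_{r/2}\le\frac12\|\Phi\|_r$, and \eqref{odd} follows.
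\end{proof}

\end{document}
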